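\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Question}[Theorem]{Question}
\newcommand{\demo}{\noindent {\sc Proof.}\;}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\lc}{\operatorname{lc}}
\newcommand{\Tr}{\operatorname{Tr}}
\begin{document}
\title[Degree bounds in positive characteristic]
{A negative solution to the polynomial degree bound problem
for invariants in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\parbox{12cm}{\small
{\sc Abstract.}
In characteristic zero, the invariants of a fixed reductive group are
generated in a degree which is polynomial in the size of the representation.
We show that this fails in every positive characteristic, already for $SL_2$.
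More precisely, a reductive group whose identity component is not a torus
has representations of size at most $n$ which need generators of degree
above $\exp(n^c)$, for some $c>0$ and all large $n$. The proof reduces the
matter to a reconstruction problem for certain configurations of points on
the line. Its solution lets us place the Mayr--Meyer syzygies inside a
module of covariants.}

\vspace{5mm}

\mbox{\small AMS subject classification (2020): 13A50; 14L24; 13P10; 20G05}

\section{Introduction}

We work over an algebraically closed field $k$. Let $G$ be a reductive
group, not necessarily connected, given as a closed subgroup of some
$SL_\ell$. For a finite-dimensional rational representation $V$, let
$\beta(V)$ be the least integer such that $k[V]^G$ is generated by
invariants of degree at most $\beta(V)$. It is finite by theorems of
Hilbert, Nagata~\cite{Nagata} and Haboush~\cite{Haboush}.
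We say that $V$ has {\em size at most $n$} if $\dim V\le n$ and the matrix
coefficients of $V$ are polynomials of degree at most $n$ in the entries
of $g\in G$. Derksen~\cite{Derksen} proved the following.

\begin{Proposition}\label{Char0}
In characteristic zero there is a constant $C$, depending only on $G$,
such that $\beta(V)\le n^C$ whenever $n\ge2$ and $V$ has size at most $n$.
\end{Proposition}

The case of $SL_2$ goes back to Jordan~\cite{Jordan}, and the first general
bound, which was not polynomial, to Popov~\cite{Popov}. The main step in
\cite{Derksen} is an inequality which implies
\begin{equation}\label{DerksenIneq}
\beta(V)\le\max\left(2,\ \tfrac38\,\sigma(V)^2\dim V\right),
\end{equation}
where $\sigma(V)$ is the degree needed to define the null cone. It rests on
the Cohen--Macaulay property of $k[V]^G$, which is lost in positive
characteristic~\cite{Kemper}. The conclusion can nevertheless survive.
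For finite groups, Symonds~\cite{Symonds} proved a bound linear in
$\dim V$ in all characteristics. For quivers, Derksen and
Makam~\cite{DM1} obtained polynomial bounds by means of good filtrations.
To our knowledge the general problem has remained open, even for $SL_2$.

\begin{Question}\label{Qbound}
Does Proposition \ref{Char0} hold in characteristic $p>0$?
\end{Question}

\begin{Remark}
It is essential that the group be fixed. The exponential lower bounds of
\cite{DM2} concern groups of growing rank. The lower bounds known to us
for a fixed group in characteristic $p$, such as those of \cite{DKZ} for
matrix invariants, are polynomial in the size.
\end{Remark}

Theorems \ref{ThmSL2} and \ref{ThmG} below answer Question \ref{Qbound}
in the negative. Unless the identity component of $G$ is a torus, there is
$c>0$ such that, for all large $n$, some $V$ of size at most $n$ has
\[
\beta(V)>\exp(n^c)\ .
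\]
Among connected groups, the tori are thus the only ones for which
Proposition \ref{Char0} survives.

A reconstruction problem also appears in the article of Abdesselam~\cite{Abd}. There, following
Beauville, one deletes in turn each point of a five-point set on the line,
and multiplies out the five resulting $j$-invariants into a norm form. The
coefficients of that form are shown to generate all invariants of degree
divisible by $48$, whence the five points can be reconstructed.
Here the link between reconstruction and generation runs in the opposite
direction. Our configurations are the sets $E\cup\{\infty\}\subset\PP^1$,
where $E\subset k$ is an additive subgroup of order $q=p^r$. They have
$r-1$ moduli, and $E$ is at the same time a group of translations in $SL_2$.

\begin{Question}\label{Qreconst}
Is there an $SL_2$-module $M$, of size polynomial in $q$, such that a
general $E$ can be reconstructed, up to homothety, from the values which
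the {\em linear} invariants of $M$ take on the fixed space $M^E$?
\end{Question}

Proposition \ref{Keyprop} provides such a module, by deleting in turn each
intermediate term of an additive equation for $E$. Linear equations with
constant coefficients on copies of $M$ then become, on fixed spaces, linear
equations whose coefficients depend at will on the moduli of $E$. The
solutions of such equations may need a degree doubly exponential in $r$,
by the theorem of Mayr and Meyer~\cite{MM}. A norm form carries the
construction from $SL_2$ to the other groups.

Some of these ingredients have antecedents. Invariants of a varying subgroup
$E$ were studied in~\cite{CSW}. Building a module from cohomology classes,
so that its restrictions single out a prescribed locus, is an idea of
Carlson~\cite{Carlson}. The Mayr--Meyer examples were transplanted into
prime ideals, by other means, in~\cite{MP}.

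Section \ref{Prelim} collects the background. The construction and the
lower bound for $SL_2$ occupy Section \ref{Constr}. Section \ref{General}
treats arbitrary reductive groups and compares generation with separation.
Section \ref{Todo} lists what is left open.

\section{Preliminaries on covariants, configurations and syzygies}
\label{Prelim}

From now on $k$ has characteristic $p>0$. Constants implied by $O(\cdot)$
depend only on $G\subset SL_\ell$, hence possibly on $p$.

\subsection{Sizes and covariants}
A function on $G$ has {\em degree at most $d$} if it is a polynomial of
degree at most $d$ in the matrix entries. Such functions form a space of
dimension at most $(d+1)^{\ell^2}$, stable under left and right
translations. Passing to a submodule does not increase the size, and
passing to the dual multiplies it by at most $\ell$.
A {\em covariant} $M\to N$ is a $G$-equivariant polynomial map between
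two representations.

\begin{Lemma}\label{Cov}
Every covariant $M\to N$ is a linear combination, with coefficients in
$k[M]^G$, of covariants of degree less than $\beta(M\oplus N^*)$.
\end{Lemma}

\demo
The ring $k[M\oplus N^*]^G$ is bigraded, so its generators can be taken
bihomogeneous. Its parts of degree zero and one with respect to $N^*$ are
$k[M]^G$ and the module of covariants. A product of generators lying in the
latter has one factor of degree one with respect to $N^*$, the others being
in $k[M]^G$.
\qed

\subsection{Binary forms and additive configurations}
\label{Config}
Let $S_m$ be the $SL_2$-module of binary forms of order $m$. We identify it
with the polynomials in $t$ of degree at most $m$, and write $\lc(g)$ for
the coefficient of $t^m$ in $g\in S_m$. One of the two standard unipotent
subgroups acts by $g(t)\mapsto g(t+e)$, $e\in k$.

Let $E\subset k$ be an additive subgroup of order $q=p^r$. As is classical,
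\[
f(t)=\prod_{e\in E}(t-e)=\sum_{i=0}^r a_i t^{p^i},
\qquad a_r=1,\quad a_0\ne0,
\]
and every polynomial of this shape arises from some $E$. The form $f$ is
fixed by $E$. We call $E$ {\em general} if all the $a_i$ are nonzero, and
then put
\begin{equation}\label{jdef}
j(E)=\left(\frac{a_0^p}{a_1}:\frac{a_1^p}{a_2}:\cdots:
\frac{a_{r-1}^p}{a_r}\right)\in\PP^{r-1}.
\end{equation}
Solving recursively for the $a_i$ shows that $j(E)$ determines $E$ up to
homothety.

\begin{Remark}
For $p=r=2$ and $E=\{0,1,\lambda,\lambda+1\}$, the configuration has five
points. The ratio of the two coordinates of $j(E)$ is
$(\lambda^2+\lambda+1)^3/\lambda^2(\lambda+1)^2$. This is the
$j$-invariant of the four-point subset $\{0,1,\lambda,\infty\}$,
without its numerical factor.
\end{Remark}

We need a parametrization. Let $\rho=r-1$ and
$s=(s_1,\ldots,s_\rho)\in(k^\times)^\rho$. Put $s_0=c_0=1$,
$c_{i+1}=c_i^p/s_i$, and
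\[
f_s(t)=\sum_{i=0}^r\frac{c_i}{c_r}\,t^{p^i}.
\]
Since $c_i^{-1}=\prod_{h<i}s_h^{p^{i-1-h}}$, the coefficients of the monic
polynomial $f_s$ are monomials in $s$ of degree less than $q$. Its roots
are simple and form a general subgroup $E_s$, with
\begin{equation}\label{jEs}
j(E_s)=(1:s_1:\cdots:s_\rho).
\end{equation}

Write $\Tr=\sum_{e\in E}e$ for the trace operator on $E$-modules.

\begin{Lemma}\label{Free}
\noindent 1) $S_{q-1}$ and $S_{2q-1}$ are free modules over the group
algebra of $E$.

\noindent 2) If $\epsilon:\Pi\to H$ is a surjection of $E$-modules and
$\Pi$ is free, then $\epsilon(\Pi^E)=\Tr H$.
\end{Lemma}

\demo
By interpolation, $S_{q-1}$ is the module of all functions on $E$, and
$S_{2q-1}=S_{q-1}\oplus fS_{q-1}$. The second assertion follows from
$\Pi^E=\Tr\Pi$.
\qed

\medskip

Recall also that the dual of a free module is free, as is its tensor
product with any $E$-module.

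\subsection{Linear systems with no small solutions}
We quote two theorems. The first is due to Mayr and Meyer~\cite{MM}; see
also~\cite{BS}. The polynomials in it are differences of two monomials,
and it holds over any field.

\begin{Proposition}\label{MM}
There is an absolute constant $C_0$ with the following property. For each
$m\ge1$ there are polynomials $g_0,\ldots,g_b$ of degree at most $C_0$ in
at most $C_0m$ variables, with $b\le C_0m$, such that
$g_0\in(g_1,\ldots,g_b)$, while every expression
$g_0=\sum_{i\ge1}y_ig_i$ has some $y_i$ of degree at least $2^{2^m}$.
\end{Proposition}

The second is the effective Nullstellensatz, in the form given by
Jelonek~\cite[Theorem 1.1]{Jelonek}.

\begin{Proposition}\label{Null}
Let $X$ be an irreducible closed subvariety of an affine space, of positive
dimension. If polynomials $F_\nu$ of degree at most $D$ have no common zero
on $X$, then $1=\sum h_\nu F_\nu$ on $X$, for some polynomials $h_\nu$ with
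$\deg(h_\nu F_\nu)\le2\deg(X)D^{\dim X}$.
\end{Proposition}

Together they give a lower bound which is felt at a single point.

\begin{Lemma}\label{System}
There is an absolute constant $\gamma>0$ such that, for all large $\rho$
and every $\zeta\in k^\rho$, one can find a matrix
\[
A(z)=A_0+z_1A_1+\cdots+z_\rho A_\rho,
\]
with constant $A_i$ and with $w\le2^\rho$ columns, for which:

\noindent 1) the system $A(z)y=0$ has a solution $y\in k[z]^w$ with $y_1=1$;

\noindent 2) every solution $y\in k[z]^w$ with $y_1(\zeta)\ne0$ has degree
greater than $2^{2^{\gamma\rho}}$.
\end{Lemma}

\demo
Take $m=\lfloor\rho/C_0\rfloor$ in Proposition \ref{MM}, and write
$g_i=\sum_\mu g_{i\mu}\,\mu$, where $\mu$ runs over the monomials of degree
at most $C_0$ in $z_1,\ldots,z_\rho$. Consider the equations
\[
y_{i,z_h\mu}=z_h\,y_{i,\mu}\quad(\deg(z_h\mu)\le C_0),
\qquad \sum_{i,\mu}g_{i\mu}\,y_{i,\mu}=0,
\]
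with $y_{0,1}$ listed as the first unknown. The number of unknowns is
polynomial in $\rho$. The solutions are given by
$y_{i,\mu}=\mu\,y_{i,1}$ with $\sum y_{i,1}g_i=0$. So there are solutions
with first entry $1$, and all of them have degree at least $2^{2^m}$.

Let $\gamma=1/(2C_0)$ and $D=2^{2^{\gamma\rho}}$. Suppose that the first
entries of the solutions of degree at most $D$ have no common zero.
Proposition \ref{Null} then yields a combination of these solutions with
first entry $1$ and degree at most $2D^\rho+D$. For large $\rho$ this is
less than $2^{2^m}$, a contradiction. A common zero therefore exists, and
a translation of the variables moves it to $\zeta$.
\qed

\section{The invariant theory constructions}
\label{Constr}

\subsection{The basic construction}
Suppose $G$ comes with a closed embedding $u:\Ga\to G$, through which the
subgroups $E\subset k$ act. A {\em detector of rank $r$} is a $G$-module
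$M$ together with $G$-invariant linear forms
\[
\psi=(\psi_0,\ldots,\psi_{r-1}):M\longrightarrow k^r
\]
having the following property. For every general $E$ of order $q=p^r$,
with $j(E)=(j_0:\cdots:j_{r-1})$,
\begin{equation}\label{Detect}
\psi(M^E)=k\cdot(j_0^q,\ldots,j_{r-1}^q).
\end{equation}
We now build one for $SL_2$. For a power $Q$ of $p$, let $\tau_Q(g)$ be the
coefficient of $t^{Q-1}$ in $g$.

\begin{Lemma}\label{Middle}
For $g\in S_{2Q-1}$ and $e\in k$,
\[
\tau_Q\big(g(t+e)\big)=\tau_Q(g)+\lc(g)\,e^Q.
\]
On $S_{2Q-2}$ the linear form $\tau_Q$ is $SL_2$-invariant.
\end{Lemma}

\demo
The formula is clear for $t^i$ with $i<Q$. For $t^{Q+i}$ with $0\le i<Q$,
the coefficient of $t^{Q-1}$ in $(t^Q+e^Q)(t+e)^i$ is $e^Q$ if $i=Q-1$,
and zero otherwise. It follows that the middle coefficient of a form of
order $2Q-2$ is invariant under translations. By symmetry it is invariant
under the opposite unipotent subgroup, and the two generate $SL_2$.
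\qed

\medskip

Put $m_h=2q(p^h-1)$ for $0\le h\le r+1$, so that $S_{m_0}=k$. Let
\[
H=S_{2q-2}^*,\qquad \Pi=S_{q-1}\otimes S_{q-1}^*\otimes H,
\]
and let $\epsilon:\Pi\to H$ be the contraction of the first two factors.
Define
\[
\mu_h:S_{m_h}\longrightarrow H,\qquad
\mu_h(g)(F)=\tau_{qp^h}(gF).
\]
Since $gF$ has order $2qp^h-2$, these maps are $SL_2$-equivariant.

\begin{Lemma}\label{Obstruction}
Let $E$ have order $q$ and let $g_h\in S_{m_h}^E$ for $0\le h\le r+1$. Then
$\sum_h\mu_h(g_h)$ belongs to $\epsilon(\Pi^E)$ if and only if
\[
\sum_h\lc(g_h)\,e^{qp^h}=0\qquad\text{for all }e\in E.
\]
\end{Lemma}

\demo
Both $\epsilon$ and the restriction map $S_{2q-1}^*\to H$ are surjections
from free $E$-modules. By Lemma \ref{Free}, $\epsilon(\Pi^E)$ thus consists
of the linear forms on $S_{2q-2}$ which have an $E$-invariant extension to
$S_{2q-1}$. One extension of $\sum\mu_h(g_h)$ is
\[
\Phi(F)=\sum_h\tau_{qp^h}(g_hF),\qquad F\in S_{2q-1}.
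\]
The others differ from it by multiples of the $E$-invariant form $\lc$.
So an invariant extension exists exactly when $\Phi$ is invariant. As
$g_h(t+e)=g_h(t)$ for $e\in E$, Lemma \ref{Middle} gives
\[
\Phi\big(F(t+e)\big)-\Phi(F)=\lc(F)\sum_h\lc(g_h)\,e^{qp^h},
\]
which proves the claim.
\qed

\medskip

Let $M$ be the space of all tuples
\[
g\in S_{m_{r+1}},\qquad g_{ih}\in S_{m_h},\qquad \pi_i\in\Pi
\qquad(1\le i\le r,\ \ 0\le h\le r,\ \ h\ne i)
\]
which satisfy the $r$ equations
\begin{equation}\label{Mdef}
\mu_{r+1}(g)-\sum_{\substack{0\le h\le r\\ h\ne i}}\mu_h(g_{ih})
=\epsilon(\pi_i),\qquad 1\le i\le r.
\end{equation}
The $i$-th term has been deleted from the $i$-th equation, while the form
$g$ is common to all of them. This is an $SL_2$-module, on which the scalars
$\psi_{i-1}=g_{i0}$ are invariant linear forms.

\subsection{The main results}
We first answer Question \ref{Qreconst}.

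\begin{Proposition}\label{Keyprop}
$(M,\psi)$ is a detector of rank $r$ for $SL_2$. Its dimension is
$O(q^4)$, and its matrix coefficients are even polynomials of degree
$O(q^2)$.
\end{Proposition}

\demo
The last sentence holds for the direct sum in which $M$ was defined, since
the $m_h$ are even and at most $2pq^2$. It therefore holds for $M$.

Let $E$ be general, with polynomial $f=\sum a_it^{p^i}$. Given an element
of $M^E$, write $\lc(g)=b^q$ and $\lc(g_{ih})=b_{ih}^q$. By
Lemma \ref{Obstruction}, each polynomial
\[
R_i(t)=b\,t^{p^{r+1}}-\sum_{\substack{0\le h\le r\\ h\ne i}}b_{ih}\,t^{p^h}
\]
vanishes on $E$. So does $bf^p-R_i$, which has degree at most $q$ and is
thus a scalar multiple of $f$. The scalar is determined by the absence of
$t^{p^i}$ from $R_i$:
\begin{equation}\label{Ri}
R_i=b\left(f^p-\frac{a_{i-1}^p}{a_i}\,f\right).
\end{equation}
Comparing the coefficients of $t$, we obtain
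\[
\psi_{i-1}=b_{i0}^q=(ba_0)^q\left(\frac{a_{i-1}^p}{a_i}\right)^q .
\]
In view of (\ref{jdef}), this is one inclusion in (\ref{Detect}).

Conversely, take $b=1$ and define the $b_{ih}$ by (\ref{Ri}). The forms
\[
g=f^{m_{r+1}/q},\qquad g_{ih}=b_{ih}^q\,f^{m_h/q}
\]
are fixed by $E$. Lemma \ref{Obstruction} supplies $\pi_i\in\Pi^E$
satisfying (\ref{Mdef}). The resulting element of $M^E$ has nonzero image
under $\psi$.
\qed

\medskip

The next statement converts reconstruction into a lower bound.

\begin{Proposition}\label{Convert}
Suppose that, for all large $r$, the group $G$ has a detector of rank $r$
and size $q^{O(1)}$. Then there is $c>0$ such that, for all large $n$, some
representation $V$ of size at most $n$ has $\beta(V)>\exp(n^c)$.
\end{Proposition}

\demo
Let $(M,\psi)$ be such a detector and let $\rho=r-1$. We write
$s^q=(s_1^q,\ldots,s_\rho^q)$.

We begin by choosing fixed vectors which depend polynomially on $s$.
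A vector $v\in M$ is fixed by $E_s$ exactly when $u(t)v-v$, a polynomial in
$t$ of degree $q^{O(1)}$, has zero remainder on division by $f_s(t)$. This
is a linear system in $v$ whose coefficients are polynomials of degree
$q^{O(1)}$ in $s$. Add the equation $\psi_0(v)=1$. By (\ref{jEs}) and
(\ref{Detect}) the enlarged system is solvable for every
$s\in(k^\times)^\rho$. Comparing ranks at a general point, we see that it
is solvable over $k(s)$. Cramer's rule, with the denominator cleared, gives
a polynomial map $s\mapsto v(s)$ of degree $q^{O(1)}$ such that
\[
v(s)\in M^{E_s}\ \text{ for all }s\in(k^\times)^\rho,
\qquad \psi_0(v(s))\not\equiv0.
\]
Fix $s^\circ\in(k^\times)^\rho$ with $\psi_0(v(s^\circ))\ne0$.

Apply Lemma \ref{System} with $\zeta=(s^\circ)^q$, and define
\[
N=\Big\{(v_1,\ldots,v_w)\in M^w\ :\
\sum_{i=0}^\rho A_i\,\big(\psi_i(v_1),\ldots,\psi_i(v_w)\big)^T=0\Big\}.
\]
This is a submodule of $M^w$, because the $\psi_i$ are invariant. Since
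$w\le q$, the representation $V=M\oplus N^*$ has size $q^{O(1)}$.

Homogenize the solution in Lemma \ref{System} 1) to a vector
$Y(z_0,\ldots,z_\rho)$ of forms of a common degree $d$. Then
$\sum_iz_iA_iY=0$ and $Y_1=z_0^d$. Consequently
\[
v\longmapsto\big(Y_1(\psi(v))\,v,\ \ldots,\ Y_w(\psi(v))\,v\big)
\]
is a covariant $M\to N$. The value of $\psi_0$ on its first component is
$\psi_0(v)^{d+1}$, which does not vanish at $v(s^\circ)$. By
Lemma \ref{Cov} there must be a covariant
$\Gamma=(\Gamma_1,\ldots,\Gamma_w):M\to N$, of degree less than $\beta(V)$,
with $\psi_0(\Gamma_1(v(s^\circ)))\ne0$. Put
\[
y_h(s)=\psi_0\big(\Gamma_h(v(s))\big),\qquad 1\le h\le w.
\]
These are polynomials of degree at most $q^{O(1)}\beta(V)$, and
$y_1(s^\circ)\ne0$.

By equivariance, $\Gamma_h(v(s))$ is fixed by $E_s$. The detector property
forces
\[
\psi\big(\Gamma_h(v(s))\big)=y_h(s)\,(1,s_1^q,\ldots,s_\rho^q).
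\]
The equations of $N$ now read $A(s^q)\,y(s)=0$. This holds on
$(k^\times)^\rho$, hence identically. Write
\[
y(s)=\sum_{a\in\{0,\ldots,q-1\}^\rho}s^a\,y^{(a)}(s^q).
\]
The monomials $s^a$ form a basis of $k[s]$ over $k[s^q]$, so each
$y^{(a)}(z)$ solves $A(z)y=0$. At least one of them has
$y_1^{(a)}(\zeta)\ne0$. Lemma \ref{System} 2) gives
\[
q^{O(1)}\beta(V)>2^{2^{\gamma(r-1)}}.
\]

Choose $C_1$ so that, for large $r$, both the factor on the left and the
size of $V$ are at most $q^{C_1}$. Given $n$, take
$r=\lfloor(\log_pn)/C_1\rfloor$. Then $V$ has size at most $n$, and
$\beta(V)>\exp(n^c)$ for large $n$, provided
$0<c<\gamma/(C_1\log_2p)$.
\qed

\medskip

Combining the two propositions settles Question \ref{Qbound}.

\begin{Theorem}\label{ThmSL2}
In every characteristic $p>0$ there is $c>0$ such that, for all large $n$,
the group $SL_2$ has a representation $V$ of size at most $n$ with
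$\beta(V)>\exp(n^c)$.
\end{Theorem}

\section{Arbitrary reductive groups and the relation to separation}
\label{General}

\subsection{Arbitrary reductive groups}
Suppose that the identity component $G^\circ$ is not a torus. We use the
standard structure theory, for which see~\cite{Springer}. Fix a maximal
torus $T$ and a Borel subgroup $B\supset T$ of $G^\circ$. Let $\alpha$ be
the highest root of one irreducible component of the root system. Its root
subgroup $U$ is normalized by $B$. The centralizer $L$ of
$(\ker\alpha)^\circ$ in $G^\circ$ is a Levi subgroup with roots
$\pm\alpha$, and its adjoint quotient is $PGL_2$. We choose the isomorphism
$u:\Ga\to U$ so that $u(e)$ maps to the translation by $e$.

The matrix coefficients of the module $M$ in Proposition \ref{Keyprop} are
even. So $M$ is a $PGL_2$-module, and hence a detector for $L$, with matrix
coefficients of degree $O(q^2)$. We will induce it to $G$.

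\begin{Lemma}\label{Fusion}
Let $E'$ be a subgroup of $U$, and let $x\in G$ satisfy
$x^{-1}E'x\subset L$. Then $x^{-1}E'x$ is conjugate to $E'$ in $L$.
\end{Lemma}

\demo
We may assume that $E'$ contains an element $e\ne1$. The unipotent element
$x^{-1}ex$ of $L$ is $L$-conjugate to an element of $U$. After multiplying
$x$ on the right by an element of $L$, we thus have $x^{-1}Ux\cap U\ne1$.
Every component of $G$ contains an element normalizing both $B$ and $T$, so
the Bruhat decomposition gives $x=b\nu b'$ with $b,b'\in B$ and
$\nu\in N_G(T)$. The root subgroup $\nu^{-1}U\nu$ then meets $U$
nontrivially, and so equals $U$. Hence $x$ normalizes $U\cong\Ga$. It acts
there by a nonzero scalar, as does a suitable element of $T\subset L$.
\qed

\begin{Proposition}\label{Induce}
For every $r\ge1$ the group $G$ has a detector of rank $r$ and size
$q^{O(1)}$.
\end{Proposition}

\demo
Call a regular map $\phi:G\to M$ a {\em section} if
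$\phi(gl)=l^{-1}\phi(g)$ for all $l\in L$. The group $G$ acts on sections by
left translation. Let $M_\delta$ be the module of sections of degree at
most $\delta$ for which $\psi\circ\phi$ is constant. This constant provides
$r$ invariant linear forms on $M_\delta$. If $\delta=q^{O(1)}$, then
$M_\delta$ has size $q^{O(1)}$.

Let $E$ be general of order $q$, and let $z$ span the line $\psi(M^E)$.
If a section $\phi$ is fixed by $E$, then $\phi(1)\in M^E$, so
$\psi(\phi(1))\in kz$. It remains to find an $E$-fixed section with
$\psi\circ\phi=z$ whose degree is $q^{O(1)}$, uniformly in $E$. We do so
locally first, and then patch by means of a norm form.

Let $R^-$ and $R^+$ be the unipotent radicals of opposite parabolic
subgroups of $G^\circ$ with Levi subgroup $L$. Multiplication identifies
$R^-\times R^+\times L$ with an open set $\Omega\subset G$. It is stable
under $L$ on both sides, and the projection $\theta:\Omega\to L$ satisfies
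$\theta(lgl')=l\theta(g)l'$. The variety $G/L$ is
affine~\cite{Richardson}. So there is $b\in k[G/L]$ which vanishes outside
$\Omega$ but not at $1$. Replacing $b$ by a power, we may assume that the
matrix entries of $b\theta$, extended by zero, are regular on $G$. Fix a
finite-dimensional $G$-stable space $W$ which generates the algebra
$k[G/L]$ and contains $1$ and $b$. These choices do not depend on $r$ or $E$.

Let $x\in G$, and let $E'=E\cap xLx^{-1}$ be the stabilizer of $xL$ in $E$.
By Lemma \ref{Fusion} and the $L$-invariance of $\psi$, some $v\in M$ with
$\psi(v)=z$ is fixed by $x^{-1}E'x$. On $x\Omega$ put
\[
\phi_0(g)=\theta(x^{-1}g)^{-1}v.
\]
This map transforms like a section, is invariant under $E'$ on the left,
and satisfies $\psi\circ\phi_0=z$. For a suitable $m=O(q^2)$, the map
$b(x^{-1}g)^m\phi_0(g)$ extends by zero to a section of degree $O(q^2)$.
For each $e\in E\setminus E'$ choose $\omega_e\in W$ with $\omega_e(ex)=0$
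and $\omega_e(x)\ne0$. Set
\[
\chi_0(g)=b(x^{-1}g)^m\prod_{e\in E\setminus E'}\omega_e(g),
\qquad \chi(g)=\prod_{e\in E'}\chi_0(eg).
\]
Then $\chi$ is $E'$-invariant, $\chi(x)\ne0$, and $\chi(ex)=0$ for
$e\in E\setminus E'$. Moreover $\chi\phi_0$ is an $E'$-fixed section.
Define
\[
\phi_x(g)=\sum_{e\in E/E'}(\chi\phi_0)(eg),\qquad
a_x(g)=\sum_{e\in E/E'}\chi(eg).
\]
Both are fixed by $E$, and we have $\psi\circ\phi_x=a_xz$ and
$a_x(x)\ne0$. The section $\phi_x$ has degree $O(q^3)$, and $a_x$ is a
polynomial of degree $O(q^3)$ in the elements of $W$.

Choose finitely many of these pairs, say $(\phi_\nu,a_\nu)$, so that the
$a_\nu$ have no common zero. Apply Proposition \ref{Null} in the affine
space $W^*$, to the $a_\nu$ together with a fixed set of equations for
$G/L\subset W^*$. This gives $1=\sum h_\nu a_\nu$, with $h_\nu\in k[G/L]$
of degree $q^{O(1)}$. The $h_\nu$ need not be $E$-invariant, but the
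coefficients of the norm form
\[
\prod_{e\in E}\Big(\sum_\nu h_\nu(eg)\,X_\nu\Big)
\]
in the indeterminates $X_\nu$ are. On substituting $X_\nu=a_\nu$, every
factor becomes $1$. Expanding, we get $1=\sum H_\nu a_\nu$ with
$H_\nu\in k[G/L]^E$ of degree $q^{O(1)}$. The section
$\phi=\sum H_\nu\phi_\nu$ has the required properties.
\qed

\begin{Theorem}\label{ThmG}
Let $G$ be a reductive group in characteristic $p>0$ whose identity
component is not a torus. There is $c>0$ such that, for all large $n$, some
representation $V$ of size at most $n$ has $\beta(V)>\exp(n^c)$.
In particular, the conclusion of Proposition \ref{Char0} holds for a
connected reductive group in characteristic $p$ if and only if that group
is a torus.
\end{Theorem}

\demo
The first assertion follows from Propositions \ref{Induce} and
\ref{Convert}. The invariants of a torus are spanned by the monomials of
weight zero. The degrees of their generators are thus independent of the
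characteristic, and Proposition \ref{Char0} applies.
\qed

\subsection{The relation to separating invariants}
In~\cite{Abd} generation is used to separate orbits. We record that, in our
examples, separation is far cheaper than generation. The argument is that
of Haboush~\cite{Haboush} for $SL_2$, with the degrees kept track of.

\begin{Proposition}\label{Separate}
Let $V$ be an $SL_2$-module of size at most $n$. Two vectors which are
separated by an invariant are separated by one of degree at most
$2^{10}pn^{25}$.
\end{Proposition}

\demo
Their orbit closures $X$ and $X'$ are disjoint and have dimension at most
$3$. By B\'ezout's inequality they have degree at most $2n^3$, and $X$ is
the zero set of polynomials of at most that degree~\cite{Heintz}.
Proposition \ref{Null} on $X'$ yields a polynomial $h$ of degree at most
$m=32n^{12}$ which is $0$ on $X$ and $1$ on $X'$. (If $X'$ is a point this
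is immediate.)

Let $a$ and $b$ be the rows of $g\in SL_2$, and write $(ab)$ for their
determinant. Let $Q$ be the least power of $p$ exceeding $mn$. For
$v\in V$, take the part of $g\mapsto h(gv)$ which has equal degrees in $a$
and $b$. Using $(ab)=1$, it can be written uniquely as a form $h_v(a,b)$ of
bidegree $(Q-1,Q-1)$. We have $h_{gv}(a,b)=h_v(ag,bg)$. The determinant of
the $Q\times Q$ matrix of coefficients of $h_v$ is therefore an invariant,
of degree at most $Qm\le pm^2n$ in $v$. It vanishes on $X$. On $X'$ we have
$h_v=(ab)^{Q-1}$, whose matrix is antidiagonal with entries
$\pm\binom{Q-1}{i}\ne0$.
\qed

\medskip

The representations of Theorem \ref{ThmSL2} thus have
$\sigma(V)=n^{O(1)}$. So in characteristic $p$ inequality
(\ref{DerksenIneq}) fails, and so does every bound for $\beta(V)$ which is
polynomial in $\sigma(V)$ and $\dim V$.

\section{Some remaining questions}
\label{Todo}

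\subsection{Classical Invariant Theory}
Our representations are built for the purpose. We have not decided whether
the invariants of a single binary form of order $d$ are generated in degree
polynomial in $d$, either in a fixed characteristic $p$ or over the integers.

\subsection{Computational Algebra}
A detector of size $n$, as constructed here, controls $O(\log n)$
parameters. This is why a doubly exponential input produces a singly
exponential bound. It would be interesting to know whether, for fixed $G$,
one always has $\beta(V)\le\exp(n^{O(1)})$.

\subsection{Representation Theory}
Detectors of rank at least two are never completely reducible: otherwise
$\psi(M^E)$ would equal $\psi(M)$ for every $E$. Does
Proposition \ref{Char0} hold in characteristic $p$ for completely
reducible $V$?

\begin{thebibliography}{99}

\bibitem{Abd}
A.~Abdesselam.
\newblock A computational solution to a question by Beauville on the
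invariants of the binary quintic.
\newblock {\em J. Algebra}, vol.~303, pp.~771--788, 2006.

\bibitem{BS}
D.~Bayer and M.~Stillman.
\newblock On the complexity of computing syzygies.
\newblock {\em J. Symbolic Comput.}, vol.~6, pp.~135--147, 1988.

\bibitem{CSW}
H.~E.~A.~Campbell, R.~J.~Shank and D.~L.~Wehlau.
\newblock Rings of invariants for modular representations of elementary
abelian $p$-groups.
\newblock {\em Transform. Groups}, vol.~18, pp.~1--22, 2013.

\bibitem{Carlson}
J.~F.~Carlson.
\newblock The variety of an indecomposable module is connected.
\newblock {\em Invent. Math.}, vol.~77, pp.~291--299, 1984.

\bibitem{Derksen}
H.~Derksen.
\newblock Polynomial bounds for rings of invariants.
\newblock {\em Proc. Amer. Math. Soc.}, vol.~129, pp.~955--963, 2001.

\bibitem{DM1}
H.~Derksen and V.~Makam.
\newblock Generating invariant rings of quivers in arbitrary characteristic.
\newblock {\em J. Algebra}, vol.~489, pp.~435--445, 2017.

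\bibitem{DM2}
H.~Derksen and V.~Makam.
\newblock An exponential lower bound for the degrees of invariants of cubic
forms and tensor actions.
\newblock {\em Adv. Math.}, vol.~368, 107136, 2020.

\bibitem{DKZ}
M.~Domokos, S.~G.~Kuzmin and A.~N.~Zubkov.
\newblock Rings of matrix invariants in positive characteristic.
\newblock {\em J. Pure Appl. Algebra}, vol.~176, pp.~61--80, 2002.

\bibitem{Haboush}
W.~J.~Haboush.
\newblock Reductive groups are geometrically reductive.
\newblock {\em Ann. of Math.}, vol.~102, pp.~67--83, 1975.

\bibitem{Heintz}
J.~Heintz.
\newblock Definability and fast quantifier elimination in algebraically
closed fields.
\newblock {\em Theoret. Comput. Sci.}, vol.~24, pp.~239--277, 1983.

\bibitem{Jelonek}
Z.~Jelonek.
\newblock On the effective Nullstellensatz.
\newblock {\em Invent. Math.}, vol.~162, pp.~1--17, 2005.

\bibitem{Jordan}
C.~Jordan.
\newblock M\'emoire sur les covariants des formes binaires.
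\newblock {\em J. Math. Pures Appl. (3)}, vol.~2, pp.~177--232, 1876;
second memoir, vol.~5, pp.~345--378, 1879.

\bibitem{Kemper}
G.~Kemper.
\newblock A characterization of linearly reductive groups by their
invariants.
\newblock {\em Transform. Groups}, vol.~5, pp.~85--92, 2000.

\bibitem{MM}
E.~W.~Mayr and A.~R.~Meyer.
\newblock The complexity of the word problems for commutative semigroups
and polynomial ideals.
\newblock {\em Adv. Math.}, vol.~46, pp.~305--329, 1982.

\bibitem{MP}
J.~McCullough and I.~Peeva.
\newblock Counterexamples to the Eisenbud--Goto regularity conjecture.
\newblock {\em J. Amer. Math. Soc.}, vol.~31, pp.~473--496, 2018.

\bibitem{Nagata}
M.~Nagata.
\newblock Invariants of a group in an affine ring.
\newblock {\em J. Math. Kyoto Univ.}, vol.~3, pp.~369--377, 1964.

\bibitem{Popov}
V.~L.~Popov.
\newblock Constructive invariant theory.
\newblock {\em Ast\'erisque}, vol.~87--88, pp.~303--334, 1981.

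\bibitem{Richardson}
R.~W.~Richardson.
\newblock Affine coset spaces of reductive algebraic groups.
\newblock {\em Bull. London Math. Soc.}, vol.~9, pp.~38--41, 1977.

\bibitem{Springer}
T.~A.~Springer.
\newblock {\em Linear Algebraic Groups}.
\newblock 2nd ed., Birkh\"auser, Boston, 1998.

\bibitem{Symonds}
P.~Symonds.
\newblock On the Castelnuovo--Mumford regularity of rings of polynomial
invariants.
\newblock {\em Ann. of Math.}, vol.~174, pp.~499--517, 2011.

\end{thebibliography}

\end{document}
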